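\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\pt}{\partial_t}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
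\newcommand{\Ma}{\mathrm{Ma}}

\begin{document}

\title[Exact controllability of the compressible Euler system]{Exact controllability of the multidimensional compressible Euler system by a localized force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the barotropic compressible Euler system in a bounded domain of dimension two or three with impermeable walls. The only control is a body force supported in a set $\omega$ that is met by all acoustic rays. We show that all small $H^k$-perturbations of the rest state with the same mass, rotational or not, can be steered exactly into each other if and only if $\omega$ meets every component of the boundary. No derivatives are lost. States of size $\eps$ are connected in time $O(1/\eps)$ by flows of size $O(\eps)$, and this relation is optimal. At small Mach number it follows that large states can be connected in an arbitrarily short time. The proof splits the velocity by a Helmholtz decomposition. The potential part is handled through localized damping, an observability estimate for its time derivatives, and a regularity analysis. The vorticity is carried into $\omega$ by a sequence of small pumping cycles and is removed there.
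\end{abstract}

\maketitle

\section{Introduction}

The motion of an inviscid fluid is governed by the Euler system. For incompressible fluids its exact controllability was established by Coron \cite{Cor96} in dimension two and by Glass \cite{Gla00} in dimension three. Any two smooth states can be connected in any time by acting on an open part of the boundary, if and only if this part meets each boundary component. For a compressible fluid the system is quasilinear hyperbolic. To our knowledge, its exact controllability by localized controls has remained open in more than one space dimension. In this paper we solve this problem near equilibrium, provided that sound waves are not trapped away from the control region.

\smallskip

We investigate the system
\begin{equation}\label{eq:euler}
\begin{aligned}
\pt\rho+\div(\rho u)&=0, && t\in[0,T],\ x\in\Omega,\\
\pt u+u\cdot\nabla u+\rho^{-1}\nabla p(\rho)&=f, && t\in[0,T],\ x\in\Omega,\\
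u\cdot\nu&=0, && t\in[0,T],\ x\in\partial\Omega,
\end{aligned}
\end{equation}
for the density $\rho>0$ and the velocity $u$ in a smooth bounded domain $\Omega\subset\R^d$, $d\in\{2,3\}$, of arbitrary topology. The pressure law is any smooth function with $p'>0$, which includes polytropic gases and shallow water. The force $f$ is supported in a relatively open set $\omega\subset\ol\Omega$. There is no control in the continuity equation.

We assume that $\omega$ meets each component of $\partial\Omega$, and that it satisfies the geometric control condition of \cite{BLR92} or a more explicit multiplier condition. For instance, $\omega$ may be a collar of the boundary of any domain, or a thin neighborhood of the equatorial disc in a ball. These hypotheses are listed as (H) in Section~\ref{sec:setting}.

Theorem~\ref{thm:main} says that two admissible states at $H^k$-distance at most $\eps$ from rest can be connected in time $C/\eps$ by a classical solution which stays $C\eps$-close to rest. After rescaling one obtains a compressible version of the theorem of Coron and Glass, namely exact controllability of large states in any time if the Mach number is small, see Corollary~\ref{cor:mach}. The condition on the boundary components is necessary and the time scale is optimal by Proposition~\ref{prop:sharp}. We do not know whether the non-trapping condition can be dropped.

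\smallskip

In one space dimension much is known. Classical solutions of hyperbolic systems are treated in \cite{LR03}, a vanishing characteristic speed in \cite{CGW09}, and entropy solutions of the isentropic Euler system in \cite{Gla07}. These works follow characteristics or wave fronts along a line. On the three-dimensional torus, Nersisyan \cite{Ner11} proved approximate controllability of the compressible Euler system and exact controllability of finite-dimensional projections. His forces consist of finitely many Fourier modes and thus act everywhere. For viscous compressible fluids, local exact controllability from the whole boundary near a constant state with non-zero velocity is shown in \cite{EGG16}. Irrotational flows solve a quasilinear wave equation, and local controllability results for equations of this type can be found in \cite{Yao10}, \cite{Zha10}, \cite{ZL07}. They do not address vorticity.

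There are three main obstacles. First, the linearization of \eqref{eq:euler} at rest is not controllable, since it leaves $\curl u$ unchanged outside $\omega$. Second, the return method of \cite{Cor96} and \cite{Gla00} uses that every time-dependent harmonic gradient solves the incompressible equations. In a gas such a motion emits sound, which has to be cancelled exactly. Third, the system is quasilinear with a characteristic boundary, so that the estimates must be stable under perturbations of the principal part and must not lose derivatives.

\smallskip

Our starting point is the method of Nutt and Schnaubelt \cite{NS26} for the quasilinear Maxwell system with localized conductivity, which builds on \cite{LPS19} and \cite{Phu00}. They split off the non-propagating part of the fields, caused by charges, by a Helmholtz decomposition. For the time derivatives of the remainder they show an observability estimate which tolerates the quasilinear terms. Space derivatives are then recovered from the equations. In \eqref{eq:euler} the vorticity takes the place of the charge. We apply this scheme to the potential part of the velocity, with an artificial damping on $\omega$. By Russell's principle \cite{Rus78} the resulting decay is turned into exact controllability of potential flows in Proposition~\ref{prop:potential}. Under the geometric control condition we need observability uniformly for small time-dependent perturbations of the wave operator. We deduce it from the propagation theorem of \cite{MS78} by gluing a sequence of counterexamples along an additional variable. Compare \cite{BDL24} for time-independent perturbations on closed manifolds.

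In contrast to \cite{NS26}, the non-propagating part is now present outside $\omega$, where damping cannot reach it. We therefore move it. A small ball in $\omega$ serves as a pump. After each stroke we cancel the sound by Proposition~\ref{prop:potential}. The gas is then exactly at rest again, but its particles have been displaced. About $1/\eps$ such cycles imitate the incompressible flows of Coron and Glass and carry each particle through $\omega$. There we remove its vorticity using Weber's formula. A localized Helmholtz projection recovers the derivative lost in this formula, similarly to \cite{Con01}.

Sections~\ref{sec:notation}--\ref{sec:energy} contain the setting and the basic estimates. The rotational part is studied in Section~\ref{sec:helm}. Sections~\ref{sec:obs} and \ref{sec:reg} provide the observability estimate and the regularity analysis, which are applied to potential flows in Section~\ref{sec:potential}. The last section gives the main theorem and its proof. Results quoted from the literature are stated in the appendix.

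\section{Notation}\label{sec:notation}

Throughout, $\Omega\subset\R^d$ with $d\in\{2,3\}$ is open, bounded and connected, with $C^\infty$-boundary and outer unit normal $\nu$. A vector field $v$ is \emph{tangential} if $v\cdot\nu=0$ on $\partial\Omega$. It is a \emph{gradient} if $v=\nabla\phi$ for a single-valued $\phi\in H^1(\Omega)$. In both dimensions $\curl v$ is the matrix $(\partial_jv_i-\partial_iv_j)_{ij}$. For a diffeomorphism $\Psi$ of $\ol\Omega$ we use the pull-back
\[
\Psi^*v=\sum\nolimits_{i}(v_i\circ\Psi)\nabla\Psi_i ,
\]
which maps gradients to gradients. The Helmholtz decomposition of $v\in L^2(\Omega)$ is written as
\[
v=\PP v+\nabla\psi_v,\qquad \div\PP v=0,\quad \PP v\cdot\nu=0,\quad \int_\Omega\psi_v\dd x=0 .
\]

\subsection*{Function spaces}
We put $\partial=(\pt,\nabla)$, and multi-indices refer to space and time. We work with
\[
\cG^k([0,T])=\bigcap_{j=0}^kC^j([0,T],H^{k-j}(\Omega)),\qquad
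|V(t)|_k^2=\sum_{|\alpha|\le k}\|\partial^\alpha V(t)\|_{L^2(\Omega)}^2 .
\]
An inequality for $|V|_k$ is meant to hold at (almost) every time. We always take $k\ge4$. Then $H^k(I\times\Omega)$ embeds compactly into $C^1$ for bounded intervals $I$. Lemma~\ref{lem:product} yields
\begin{equation}\label{eq:product}
\begin{aligned}
\|\partial^\alpha U\,\partial^\beta V\|_{L^2(\Omega)}&\lesssim|U|_m|V|_m, && |\alpha|+|\beta|\le m,\quad m\ge2,\\
\|[\partial^\alpha,U]\,\partial V\|_{L^2(\Omega)}&\lesssim|\partial U|_{k-1}|V|_k, && |\alpha|\le k .
\end{aligned}
\end{equation}
Constants may depend on $\Omega$, $\omega$, $p$, $k$, and on cutoffs which have been fixed.

\section{Problem setting}\label{sec:setting}

\subsection*{Assumptions on the pressure}
Let $p\in C^\infty(0,\infty)$ with $p'>0$. We choose units such that the rest state has density $1$ and $p'(1)=1$. As unknown we use the enthalpy $h=\int_1^\rho p'(r)r^{-1}\dd r$. We write $\rho=\rho(h)$, and $c(h)=p'(\rho(h))$ denotes the squared speed of sound. For $W=(h,u)$ the system \eqref{eq:euler} becomes
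\begin{equation}\label{eq:sym}
S(W)(\pt+u\cdot\nabla)W+LW=(0,f),\qquad u\cdot\nu=0,
\end{equation}
where $S(W)=\operatorname{diag}(c(h)^{-1},I_d)$ and $LW=(\div u,\nabla h)$. The rest state is $W=0$.

\subsection*{Assumptions on the initial values}
The set $\cS^k$ of \emph{admissible states} consists of all $W_0=(h_0,u_0)\in H^k(\Omega)$ with positive density on $\ol\Omega$ and mass $\int_\Omega\rho(h_0)\dd x=|\Omega|$ that satisfy the usual compatibility conditions. This means that the fields $\pt^ju(0)$, $0\le j\le k-1$, computed formally from \eqref{eq:sym} with $f=0$, are tangential.

\subsection*{Existence of solutions}
A \emph{force} is a field $f\in H^k((0,T)\times\Omega)$ which vanishes near $t=0$ and $t=T$. For $W_0\in\cS^k$ and a force $f$, problem \eqref{eq:sym} has a solution in $\cG^k$ on some time interval. It can be continued as long as $|W|_k$ stays bounded and $\rho$ stays in a compact subset of $(0,\infty)$, see \cite{BdV93} and \cite{Sch86}. By the $L^2$-energy estimate, two $C^1$-solutions with the same initial value satisfy
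\begin{equation}\label{eq:lipschitz}
\|W_1-W_2\|_{C([0,T],L^2)}\le C\|f_1-f_2\|_{L^2((0,T)\times\Omega)},
\end{equation}
where $C$ depends on $T$, their $C^1$-norms and the range of their densities.

A \emph{control} is a force with compact support in $(0,T)\times\omega$. A \emph{trajectory of order $k$} is a solution $W\in\cG^k([0,T])$ with $W(0)\in\cS^k$ whose force is a control. Then also $W(T)$ belongs to $\cS^k$. Since controls vanish near the end points, trajectories can be concatenated. They can also be reversed, because $(h,-u)(T-t)$ solves \eqref{eq:sym} with the force $f(T-t)$.

We denote by $X(t)$ the flow of $u$ with $X(0)=\mathrm{id}$ and by $A(t)$ its inverse. These are diffeomorphisms of $\ol\Omega$ which preserve each boundary component.

\subsection*{Non-trapping conditions}
Let $\omega$ be relatively open in $\ol\Omega$. We use one of the following conditions.
\begin{itemize}
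\item[(G)] The boundary has no contact of infinite order with its tangent lines. There is a time $T'>0$ such that each generalized ray of $\Box=\pt^2-\Delta$ in $\ol\Omega$ meets $\omega$ at some time in $(0,T')$.
\item[(M)] There is a smooth tangential field $m$ with $\sum_{i,j}\partial_im_j(x)\xi_i\xi_j>0$ for all $x\in\ol\Omega\setminus\omega$ and $\xi\ne0$.
\end{itemize}
The first one is the geometric control condition of \cite{BLR92}. Tangential multipliers as in (M) were used for Neumann problems in \cite{LTZ00}. If $\omega$ contains a collar of $\partial\Omega$, then (M) holds with $m(x)=x$ cut off near the boundary. Our hypothesis now reads as follows.
\begin{itemize}
\item[(H)] Let $\Omega$ and $p$ be as above. The relatively open set $\omega\subset\ol\Omega$ meets every connected component of $\partial\Omega$ and satisfies (G) or (M).
\end{itemize}
By compactness, (H) remains true for a relatively open set $\omega_0$ with $\ol{\omega_0}\subset\omega$. In case (G) one uses here that the generalized flow is continuous. We fix such a set, an open ball $B$ with $\ol B\subset\omega_0\cap\Omega$, and a cutoff $\chi\in C^\infty(\ol\Omega,[0,1])$ with $\chi=1$ on $\omega_0$ and $\supp\chi\subset\omega$. We also fix $0\le\zeta\in C_c^\infty(0,1)$ with integral $1$.

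\section{Reformulations and energy estimates}\label{sec:energy}

\subsection*{Reformulations of the Euler system}
The momentum equation can be written as
\begin{equation}\label{eq:lamb}
\pt u+(\curl u)u+\nabla\big(h+\tfrac12|u|^2\big)=f .
\end{equation}
For each $C^1$-field $\alpha$ the chain rule gives
\begin{equation}\label{eq:lie}
\pt(X^*\alpha)=X^*\big(\pt\alpha+(\curl\alpha)u+\nabla(u\cdot\alpha)\big).
\end{equation}
We deduce a version of Weber's classical formula.

\begin{lemma}\label{lem:weber}
Let $W\in\cG^k([0,T])$ solve \eqref{eq:sym}, and let $v,w$ be $C^1$-fields. Assume that $u(0)-w(0)-v(0)$ is a gradient and that
\[
f-\pt w-(\curl w)u-A^*\pt v
\]
is a gradient at each time. Then $u-w-A^*v$ is a gradient at each time.
\end{lemma}

\begin{proof}
Formulas \eqref{eq:lamb} and \eqref{eq:lie} with $\alpha=u-w$ show that $\pt\big(X^*(u-w)-v\big)$ is a gradient. We integrate in time and apply $A^*$.
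\end{proof}

For a tangential field $b$ and a function $c>0$, both depending on $(t,x)$, we set
\begin{equation}\label{eq:def-P}
D=\pt+b\cdot\nabla,\qquad
P=\pt^2+2b\cdot\nabla\pt+\sum\nolimits_{i,j}b_ib_j\partial_i\partial_j-c\Delta .
\end{equation}
Let $\phi,g\in C^2$ with $\partial_\nu\phi=0$ and put
\begin{equation}\label{eq:ansatz}
u=\nabla\phi,\qquad h=g-\pt\phi-\tfrac12|\nabla\phi|^2,\qquad b=u,\qquad c=c(h).
\end{equation}
Then \eqref{eq:lamb} holds with $f=\nabla g$. Since $\rho'(h)=\rho/c$ and $Dh+c\div u=Dg-P\phi$, we further obtain
\begin{equation}\label{eq:mass}
\pt\rho+\div(\rho u)=\frac{\rho}{c}\,(Dg-P\phi).
\end{equation}

\subsection*{Energy estimates}
We have to perturb solutions of size $\delta$ on time intervals of length $1/\delta$. As in \cite{Sch86} and \cite{NS26}, the energy identity is only applied to time derivatives, and a div-curl estimate provides the rest. In this way no linear error terms occur.

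\begin{lemma}\label{lem:stability}
There are $\delta_0\in(0,1]$ and $C_1\ge1$ such that the following holds for all $T>0$ and $\delta\in(0,\delta_0]$. Let $\bar W\in\cG^{k+1}([0,T])$ solve \eqref{eq:sym} with a force $\bar f$, $\bar W(0)=0$, and $|\bar W|_{k+1}\le\delta$. Let $W_0\in\cS^k$, let $f'$ be a force, and set
\[
r(t)=\|W_0\|_{H^k}+\int_0^t|f'(s)|_k\dd s .
\]
If $C_1\e^{C_1\delta T}r(T)\le\delta$, then the solution $W$ with initial value $W_0$ and force $\bar f+f'$ exists on $[0,T]$ and satisfies
\begin{equation}\label{eq:stability}
|W(t)-\bar W(t)|_k\le C_1\e^{C_1\delta t}\,r(t).
\end{equation}
\end{lemma}

\begin{proof}
Let $V=W-\bar W$ and $v=u-\bar u$. The equation yields $|V(0)|_k\lesssim\|W_0\|_{H^k}$. By continuity and the continuation criterion, it suffices to show \eqref{eq:stability} on an initial interval where $|V|_k\le2\delta$. There \eqref{eq:product} implies
\begin{equation}\label{eq:difference}
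S(W)(\pt+u\cdot\nabla)V+LV=(0,f')+G,\qquad |G|_k\lesssim\delta|V|_k,
\end{equation}
since $G$ is a sum of products of $\partial\bar W$ with differences of coefficients. We define
\[
e(t)=\sum_{j=0}^k\int_\Omega S(W)\pt^jV\cdot\pt^jV\dd x+|\curl v|_{k-1}^2 .
\]

1) We apply $\pt^j$ to \eqref{eq:difference} and multiply by $\pt^jV$. The term with $L$ and all boundary terms vanish, because $u$ and $\pt^jv$ are tangential. For $j=k$ the last derivative is first replaced by a difference quotient. Next we apply $\partial^\alpha\curl$ with $|\alpha|\le k-1$ to the velocity component of \eqref{eq:difference}. This removes the enthalpy and leaves a transport equation along $u$, which we estimate in $L^2$ by means of the flow. In both cases the commutators are bounded in $L^2$ by $C\delta|V|_k$ due to \eqref{eq:product}. Hence,
\begin{equation}\label{eq:e-prime}
e'\lesssim\delta|V|_k^2+|f'|_k|V|_k .
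\end{equation}

2) We have $|f'(t)|_{k-1}\le r(t)$, since $f'$ vanishes near $0$. So \eqref{eq:difference} gives $|LV+\pt V|_{k-1}\lesssim r+\delta|V|_k$. For $i+j\le k-1$, Lemma~\ref{lem:elliptic} then yields
\[
\|\pt^jV\|_{H^{i+1}}\lesssim\|\pt^{j+1}V\|_{H^i}+e^{1/2}+r+\delta|V|_k .
\]
Iterating in $i$ and taking a small $\delta_0$, we infer $|V|_k^2\lesssim y\coloneqq e+r^2$. Now \eqref{eq:e-prime} leads to $y'\lesssim\delta y+|f'|_k\,y^{1/2}$, and Gronwall's inequality implies \eqref{eq:stability}.
\end{proof}

Taking $\bar W=0$, we see that on a fixed time interval small data and forces produce a solution with $|W|_k\lesssim r(T)$.

\section{Helmholtz decomposition}\label{sec:helm}

By Lemma~\ref{lem:weber}, one can prescribe the rotational part of the velocity through a force of the form $A^*\gamma$. This field contains $\nabla A$ and thus has one derivative less than needed. But we are free to add a gradient supported in $\omega$. We therefore introduce
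\begin{equation}\label{eq:def-K}
\cK\alpha=\chi\,\PP\alpha-\psi_\alpha\nabla\chi=\chi\alpha-\nabla(\chi\psi_\alpha).
\end{equation}
The operator $\cK$ is bounded on $L^2(\Omega)$, and $\cK\alpha$ is supported in $\supp\chi$. If $\supp\alpha\subset\omega_0$, then $\cK\alpha-\alpha$ is a gradient.

\begin{lemma}\label{lem:K}
Let $u\in\cG^k([0,T])$ be tangential with $|u|_k\le2\delta\le2$, where $\delta T\le M$. Then each $\gamma\in\cG^k([0,T])$ satisfies
\[
|\cK(A^*\gamma)(t)|_k\le C(M)\,|\gamma(t)|_k .
\]
\end{lemma}

\begin{proof}
The constants in this proof may depend on $M$. We have $(\pt+u\cdot\nabla)A=0$. The transport estimate and \eqref{eq:product} thus give $|A|_k\lesssim1$, and $X(t)$ and $A(t)$ are uniformly Lipschitz. Put $\beta(t,x)=\gamma(t,A(t,x))$. The chain rule, H\"older's inequality and Sobolev's embedding yield $|\beta|_k\lesssim|\gamma|_k$.

Let $\alpha=A^*\gamma=\sum_i\beta_i\nabla A_i$. Its curl is bilinear in $\nabla\beta$ and $\nabla A$, so that
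\[
|\alpha|_{k-1}+|\curl\alpha|_{k-1}\lesssim|\gamma|_k .
\]
By Lemma~\ref{lem:elliptic}, the norms of $\pt^j\PP\alpha$ and $\pt^j\psi_\alpha$ in $H^{k-j}$ are bounded by $C|\gamma|_k$ for $j\le k-1$. To treat $j=k$, we write
\[
\pt^{k-1}\alpha=\nabla(\beta\cdot\pt^{k-1}A)+R .
\]
Each term of $R$ is a product of a derivative of $\beta$ and a derivative of $A$, both of positive order and of total order $k$. Hence $\|R\|_{L^2}+\|\pt R\|_{L^2}\lesssim|\gamma|_k$ by \eqref{eq:product}. We have $\pt^{k-1}\PP\alpha=\PP R$, and $\pt^{k-1}\psi_\alpha-\psi_R$ equals $\beta\cdot\pt^{k-1}A$ minus its mean. One more time derivative gives the missing bounds in $L^2$.
\end{proof}

The forces in Lemma~\ref{lem:weber} depend on the solution. We next solve the resulting closed-loop problem.

\begin{proposition}\label{prop:feedback}
For each $M\ge1$ there are $\kappa,C_2>0$ with the following property. Let $\bar W$ be a trajectory of order $k+1$ on $[0,T]$ with control $\bar f$ such that $\bar W(0)=0$, $|\bar W|_{k+1}\le\delta\le\delta_0$, and $\delta T\le M$. Let the vector field $f_0$ and the matrix field $\Theta$ belong to $C_c^\infty((0,T)\times B)$, let $\gamma\in\cG^k([0,T])$ vanish near $0$ and $T$, and let $W_0\in\cS^k$. Assume that
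\[
|\Theta|_k\le M\delta,\qquad |f_0|_k+|\gamma|_k\le\delta\eta,\qquad \|W_0\|_{H^k}\le\eta\le\kappa\delta .
\]
Then there is a trajectory $W$ of order $k$ on $[0,T]$ with $W(0)=W_0$ whose control satisfies
\[
f=\bar f+f_0+\Theta(u-\bar u)+\cK(A^*\gamma).
\]
Moreover, $|W-\bar W|_k\le C_2\eta$ and $|f-\bar f|_k\le C_2\delta\eta$.
\end{proposition}

\begin{proof}
Take a compact interval $I\subset(0,T)$ outside of which $f_0$, $\Theta$ and $\gamma$ vanish. For $\Lambda>0$ let $\cB$ be the set of forces $f'$ supported in $I\times\supp\chi$ with
\[
|f'(t)|_k\le\Lambda\delta\eta\,\e^{\Lambda\delta t}\qquad\text{for almost every }t.
\]
It is convex and compact in $L^2((0,T)\times\Omega)$. For $f'\in\cB$ we have $r(t)\le\eta\e^{\Lambda\delta t}$ in Lemma~\ref{lem:stability}. If $\kappa C_1\e^{(C_1+\Lambda)M}\le1$, we obtain a solution $W$ for the force $\bar f+f'$ with
\[
|W(t)-\bar W(t)|_k\le C_1\e^{C_1M}\eta\,\e^{\Lambda\delta t}\le\delta .
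\]
Set $\Xi(f')=f_0+\Theta(u-\bar u)+\cK(A^*\gamma)$. By \eqref{eq:product} and Lemma~\ref{lem:K},
\[
|\Xi(f')(t)|_k\le C'(M)\,\delta\eta\,\e^{\Lambda\delta t}
\]
with a constant independent of $\Lambda$. We choose $\Lambda=C'(M)$ and then $\kappa$, so that $\Xi$ maps $\cB$ into itself. By \eqref{eq:lipschitz} and interpolation, $u$ depends continuously on $f'\in\cB$ in $C([0,T],C^1(\ol\Omega))$. The same is then true for $X$ and $A$. So $\Xi$ is continuous in $L^2$, and Schauder's theorem provides a fixed point.
\end{proof}

The Helmholtz projection is nonlocal, and hence a field supported in $B$ can move all particles. The next lemma is a variant of the constructions in \cite{Cor96} and \cite{Gla00}. We write $\exp Z$ for the time-one flow of a smooth tangential field $Z$.

\begin{lemma}\label{lem:flush}
Assume (H). There are $w_1,\dots,w_q\in C_c^\infty(B,\R^d)$ such that the maps $Y_i=\exp(\PP w_i)\circ\dots\circ\exp(\PP w_1)$ satisfy
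\[
\ol\Omega=Y_1^{-1}(\omega_0)\cup\dots\cup Y_q^{-1}(\omega_0).
\]
\end{lemma}

\begin{proof}
1) Let $T_x=\R^d$ for $x\in\Omega$, and let $T_x$ be the tangent space of $\partial\Omega$ for $x\in\partial\Omega$. We claim that the vectors $(\PP w)(x)$ with $w\in C_c^\infty(B,\R^d)$ fill $T_x$. Let $\xi\in T_x$ be orthogonal to all of them.

For $F\in L^4(\Omega)$, let $\varphi_F\in W^{2,4}(\Omega)\subset C^1(\ol\Omega)$ solve the Neumann problem for $\Delta\varphi_F=F-|\Omega|^{-1}\int_\Omega F\dd x$. There is a function $N\in L^{4/3}(\Omega)$ with $\xi\cdot\nabla\varphi_F(x)=\int_\Omega NF$ for all $F$. Inserting $F=\Delta\varphi$ with $\varphi\in C_c^\infty(\Omega\setminus\{x\})$, we see that $N$ is harmonic on the connected set $\Omega\setminus\{x\}$. For $w\in C_c^\infty(B\setminus\{x\},\R^d)$ and $F=\div w$ we have $(\PP w)(x)=-\nabla\varphi_F(x)$. So $\nabla N$ vanishes on $B\setminus\{x\}$, and $N$ is constant. It follows that $\xi\cdot\nabla\varphi(x)=\int_\Omega N\Delta\varphi=0$ for all smooth $\varphi$ with $\partial_\nu\varphi=0$. We can arrange $\nabla\varphi(x)=\xi$, and thus $\xi=0$.

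2) Consider the group generated by the maps $\exp(\PP w)$. By step 1) and the inverse function theorem, its orbits are open in $\Omega$, respectively in $\partial\Omega$. The orbits are thus $\Omega$ and the components of $\partial\Omega$, and each of them meets $\omega_0$. By compactness, there are finitely many group elements $\Psi_1,\Psi_2,\dots$ such that the sets $\Psi_j^{-1}(\omega_0)$ cover $\ol\Omega$. Put $\Psi_0=\mathrm{id}$. We write each $\Psi_j\circ\Psi_{j-1}^{-1}$ as a product of generators and list these generators in order.
\end{proof}

\section{Observability-type estimate}\label{sec:obs}

Let $P$ be given by \eqref{eq:def-P} with smooth coefficients on $\ol I\times\ol\Omega$, where $I$ is a bounded interval and $\epsilon=\|(b,c-1)\|_{C^1}$ is small. We consider smooth functions $\phi$ with $\partial_\nu\phi=0$ and their energy
\[
E[\phi]=\frac12\int_\Omega\big(|\pt\phi|^2+c|\nabla\phi|^2-|b\cdot\nabla\phi|^2\big)\dd x .
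\]
In this section $\|\cdot\|$ is the norm of $L^2(I\times\Omega)$. We write $P=a^{\alpha\beta}\partial_\alpha\partial_\beta$ with symmetric coefficients, summing over $\alpha,\beta\in\{0,\dots,d\}$. Since $b$ is tangential, the conormal derivative $\nu_ia^{i\beta}\partial_\beta\phi=-c\,\partial_\nu\phi$ vanishes. Integration by parts thus gives
\begin{equation}\label{eq:energy}
\frac{\mathrm d}{\mathrm dt}E[\phi]=\int_\Omega\pt\phi\,P\phi\dd x+O(\epsilon E[\phi]).
\end{equation}
If $\epsilon|I|$ is small, it follows that
\begin{equation}\label{eq:comparable}
\sup\nolimits_IE[\phi]\le2\inf\nolimits_IE[\phi]+C|I|\,\|P\phi\|^2 .
\end{equation}
The point of the next result is that its constants are uniform in $(b,c)$.

\begin{proposition}\label{prop:obs}
Assume (H). There are $l\in\N$, $T_0,\epsilon_0>0$ and $C_0\ge1$ such that
\begin{equation}\label{eq:obs}
\sup\nolimits_IE[\phi]\le C_0\Big(\int_I\int_\Omega\chi|\pt\phi|^2\dd x\dd t+\|P\phi\|^2+\|\phi\|^2\Big)
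\end{equation}
whenever $|I|=T_0$ and $\|(b,c-1)\|_{C^l}\le\epsilon_0$. Under (M) one can take $l=1$.
\end{proposition}

\begin{proof}
In the first two steps we show, for a suitable interval $I=(0,T')$ and uniformly for $(b,c-1)$ small in some $C^l$, that
\begin{equation}\label{eq:obs0}
\sup\nolimits_IE[\phi]\lesssim\Sigma\coloneqq\|\phi\|_{H^1(I\times\omega_0)}^2+\|P\phi\|^2+\|\phi\|^2 .
\end{equation}
Let $\mathfrak q=a^{\alpha\beta}\partial_\alpha\phi\,\partial_\beta\phi=|D\phi|^2-c|\nabla\phi|^2$. For a fixed smooth function $\vartheta$ we have
\begin{equation}\label{eq:lagrange}
\vartheta\phi\,P\phi=\partial_\alpha(\vartheta\phi\,a^{\alpha\beta}\partial_\beta\phi)-\vartheta\mathfrak q+O(|\phi||\partial\phi|).
\end{equation}

1) Assume (M), and let $\partial_im_j\xi_i\xi_j\ge m_0|\xi|^2$ outside $\omega_0$ with $m_0>0$. The Morawetz multiplier leads to the identity
\begin{align*}
2(m\cdot\nabla\phi)P\phi&=\partial_\alpha\big(2(m\cdot\nabla\phi)a^{\alpha\beta}\partial_\beta\phi\big)-\div(\mathfrak qm)\\
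&\quad+2\,\partial_im_j\,\partial_i\phi\,\partial_j\phi+\mathfrak q\div m+O(\epsilon|\partial\phi|^2).
\end{align*}
We add \eqref{eq:lagrange} with $\vartheta=\div m-m_0$ and integrate over $I\times\Omega$. No terms arise on $\partial\Omega$, as $m$ is tangential. Outside $\omega_0$ the main term satisfies
\[
2\,\partial_im_j\,\partial_i\phi\,\partial_j\phi+m_0\mathfrak q\ge(m_0-C\epsilon)|\partial\phi|^2 .
\]
For $T'\ge1$ we also have $\sup_I\|\phi(t)\|_{L^2}^2\lesssim\|\phi\|^2+\sup_IE[\phi]$. Young's inequality then yields
\[
\int_IE[\phi]\d t\le C\sup\nolimits_IE[\phi]+C\Sigma
\]
with $C$ independent of $T'$. We fix a large $T'$ and then a small $\epsilon$, and \eqref{eq:obs0} follows from \eqref{eq:comparable}.

2) Assume (G) for $\omega_0$ and $T'$. Suppose that \eqref{eq:obs0} fails for every choice of $l$, of the smallness bound and of the constant. For each $n\ge n_0$, where $n_0$ is large, we then find operators $P_n$ and functions $\phi_n$ with
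\[
\|(b_n,c_n-1)\|_{C^n}\le2^{-n^2},\qquad \sup\nolimits_IE[\phi_n]=1,\qquad \Sigma_n\le64^{-n}.
\]
Inequality \eqref{eq:comparable} gives $\inf_IE[\phi_n]\ge1/4$.

We glue these objects along a variable $y\in\mathbb T=\R/\mathbb Z$. Take $\vartheta_0,\vartheta_1\in C_c^\infty(1,2)$ with $\|\vartheta_0\|_{L^2}=1$ and $\vartheta_1=1$ on $\supp\vartheta_0$. Define
\[
(b,c-1)=\sum_{n\ge n_0}\vartheta_1(2^ny)\,(b_n,c_n-1),\qquad
\Phi=\sum_{n\ge n_0}2^{n/2}\vartheta_0(2^ny)\,\phi_n,
\]
and let $\mathbf P=P-\partial_y^2$ with these coefficients. The summands have disjoint supports. The function $(b,c-1)$ is smooth and vanishes to infinite order at $y=0$. Because of $\Sigma_n\le64^{-n}$, the series for $\Phi$, $\partial_y\Phi$ and $\mathbf P\Phi$ converge in $L^2$, and $\Phi$ belongs to $H^1(I\times\omega_0\times\mathbb T)$. In particular, $\Phi$ satisfies the Neumann condition.

We check that $\Phi$ is microlocally $H^1$ at every point, in the sense of Theorem~\ref{thm:propagation}. This is clear over $y\ne0$, where $\Phi$ is smooth. It holds if the covariable $\xi_y$ of $y$ is non-zero, since $\partial_y\Phi\in L^2$. (At the boundary this gives the tangential derivatives, and the normal one follows from the equation, see Theorem~B.2.9 in \cite{Hor85}.) At elliptic points we use Theorem~\ref{thm:propagation}\,a).

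The remaining points lie in the set $\{y=\xi_y=0\}$. There the symbol of $\mathbf P$ agrees to infinite order with that of $\Box-\partial_y^2$. The generalized bicharacteristic through such a point thus stays in this set, is a generalized bicharacteristic of $\Box$ in $\ol\Omega$, and has only contacts of finite order. By (G) it passes over $I\times\omega_0\times\{0\}$, so that Theorem~\ref{thm:propagation}\,b) applies.

Consequently, $\Phi$ belongs to $H^1(I'\times\Omega\times\mathbb T)$ for compact intervals $I'\subset I$. But the square of this norm dominates $\sum_n\int_{I'}E[\phi_n]\dd t=\infty$. This contradiction proves \eqref{eq:obs0}.

3) Let $T_0=T'+2$. By translation we may take $I=(-1,T'+1)$. We integrate \eqref{eq:lagrange} for $\vartheta=\theta(t)\chi(x)$, where $\theta\in C_c^\infty(I,[0,1])$ equals $1$ on $(0,T')$. Since $b$ is small, we obtain
\[
\|\phi\|_{H^1((0,T')\times\omega_0)}^2\lesssim\int_I\int_\Omega\chi|\pt\phi|^2\dd x\dd t+\|\phi\|\big(\|\phi\|+\|P\phi\|+\|\partial\phi\|\big).
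\]
We insert this into \eqref{eq:obs0}, pass to the larger interval by \eqref{eq:comparable}, and absorb $\|\partial\phi\|$ by Young's inequality.
\end{proof}

From now on we let
\begin{equation}\label{eq:k0}
k\ge k_0\coloneqq l+3,
\end{equation}
so that $H^k(I\times\Omega)$ embeds into $C^l$. Under (M) we have $k_0=4$. Under (G) the proof does not give an explicit value of $k_0$.

\section{Regularity analysis}\label{sec:reg}

Proposition~\ref{prop:obs} can be applied to time derivatives of $\phi$, since they inherit the Neumann condition. We now bound all other derivatives by them. It is important that only the $H^k$-norm of the coefficients enters.

Let $T_1>4$ be given. We set $J=(-2,T_1+1)$ and $Q=J\times\Omega$, and $\|\cdot\|_m$ denotes the norm of $H^m(Q)$. In this section constants may depend on $T_1$ and on a given function $\sigma\in C^\infty(\ol Q)$.

\begin{lemma}\label{lem:reg}
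Let $P$ have smooth coefficients, and let $\epsilon=\|(b,c-1)\|_k$ be sufficiently small. Let $\phi\in C^\infty(\ol Q)$ satisfy $\partial_\nu\phi=0$, and put $F=P\phi-D(\sigma\phi)$. For $0\le m\le k$ and each interval $I\subset J$ of length $1/4$ we have
\begin{align}
\|P\pt^m\phi-\sigma\pt^{m+1}\phi\|_0&\lesssim\|F\|_m+\epsilon\|\phi\|_{m+1}+\|\phi\|_m,\label{eq:commute}\\
\|\phi\|_{m+1}&\lesssim\|F\|_m+\|\phi\|_{H^{m+1}(I\times\Omega)}.\label{eq:apriori}
\end{align}
\end{lemma}

\begin{proof}
1) We compute
\[
P\pt^m\phi=\pt^mF+\pt^{m+1}(\sigma\phi)+\pt^m\big(b\cdot\nabla(\sigma\phi)\big)+[P,\pt^m]\phi .
\]
The commutator consists of the products of $\pt^ia^{\alpha\beta}\in H^{k-i}(Q)$ and $\pt^{m-i}\partial_\alpha\partial_\beta\phi\in H^{i-1}(Q)$ for $1\le i\le m$. Since $k-1>(d+1)/2$, Lemma~\ref{lem:product} bounds it in $L^2$ by $C\epsilon\|\phi\|_{m+1}$. The term with $b$ has the same bound, and \eqref{eq:commute} follows.

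2) For $m=0$, estimate \eqref{eq:apriori} results from \eqref{eq:energy} and Gronwall's inequality for $E[\phi]+\|\phi(t)\|_{L^2}^2$, where we average over initial times in $I$. Let $m\ge1$ and let $\Sigma_m$ be the sum of $\|\phi\|_{H^{m+1}(I\times\Omega)}$ and the right-hand side of \eqref{eq:commute}. In the same way we get $\sup_JE[\pt^m\phi]\lesssim\Sigma_m^2$. The quantities
\[
y_j=\|\pt^j\phi\|_{L^2(J,H^{m+1-j}(\Omega))}
\]
thus satisfy $y_{m+1}+y_m\lesssim\Sigma_m$. Lemma~\ref{lem:product} and the equation yield $\|\Box\phi\|_{m-1}\lesssim\Sigma_m$. We apply Lemma~\ref{lem:elliptic} to $\Delta\pt^j\phi=\pt^{j+2}\phi-\pt^j\Box\phi$, obtaining
\[
y_j\lesssim y_{j+2}+\Sigma_m,\qquad 0\le j\le m-1 .
\]
By iteration, $\|\phi\|_{m+1}\lesssim\Sigma_m$. We absorb the term $\epsilon\|\phi\|_{m+1}$ and bound $\|\phi\|_m$ by induction over $m$.
\end{proof}

\section{Control of the potential part}\label{sec:potential}

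In view of \eqref{eq:mass}, a potential force enters the wave equation in the form $Dg$. It cannot change the mass. In the linear problem we therefore admit one more scalar control $\lambda$, which will vanish in the nonlinear problem.

\begin{lemma}\label{lem:linear}
Assume (H) and \eqref{eq:k0}. There are $T_1>4$ and $\epsilon_1,C_3>0$ with the following property. Let $b$ be tangential, $\|(b,c-1)\|_k\le\epsilon_1$, and $(b,c)=(0,1)$ for $t\ge T_1$. Let $F\in H^k(Q)$ vanish for $t\notin[-3/2,-1]$. Then there are $\phi,g\in H^{k+1}(Q)$ and $\lambda\in\R$ such that
\begin{gather*}
P\phi=F+Dg+\lambda\zeta(t),\qquad \partial_\nu\phi=0,\qquad \phi=0\ \text{ for }t\notin(-7/4,T_1),\\
\supp g\subset[1,T_1]\times\supp\chi,\qquad \|\phi\|_{k+1}+\|g\|_{k+1}+|\lambda|\le C_3\|F\|_k .
\end{gather*}
\end{lemma}

\begin{proof}
We can approximate $b$, $c$ and $F$ in $H^k(Q)$ by smooth functions such that $b$ remains tangential, $(b,c)=(0,1)$ for $t\ge T_1$, and $F=0$ for $t\notin[-7/4,0]$. The assertion passes to weak limits. So we may assume that these functions are smooth. Put $\epsilon=\|(b,c-1)\|_k$.

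1) We choose $j\in\N$ with $(1-\frac1{3C_0})^j\le\frac1{25}$ and set $T_1=jT_0+2d_\Omega+4$, where $d_\Omega$ is the diameter of $\Omega$ for its intrinsic distance. Let $\sigma=\theta(t)\chi(x)$, where $\theta\in C_c^\infty((2,T_1),[0,1])$ equals $1$ on $[3,T_1-1]$. We use Lemma~\ref{lem:reg} for this function and for $\sigma=0$.

Let $0=\mu_0<\mu_1\le\cdots$ be the square roots of the Neumann eigenvalues of $-\Delta$, with orthonormal eigenfunctions $\varphi_n$. Consider the free waves $V=\sum_nV_n(t)\varphi_n$ with $V_n''+\mu_n^2V_n=0$, and set
\[
\|V\|_{(m)}^2=|V_0(T_1)|^2+|V_0'(T_1)|^2+\frac12\sum_{n\ge1}\mu_n^{2m}\big(\mu_n^2|V_n|^2+|V_n'|^2\big).
\]
For $m\ge1$ the last term equals $E[\pt^mV](T_1)$, and $\|V\|_{(m)}$ is equivalent to the norm of $H^{m+1}((T_1,T_1+1)\times\Omega)$. Let $\cW$ be the Hilbert space of free waves with the norm $\|\cdot\|_{(k)}$.

Let $\cU$ be the closure in $H^{k+1}(Q)\times\R$ of the pairs $(g,\lambda)$ with smooth $g$ supported in $[1,T_1]\times\supp\chi$. For such a pair, Lemma~\ref{lem:wave} gives a solution of $P\phi=Dg+\lambda\zeta$, $\partial_\nu\phi=0$, that vanishes for $t\le0$. For $t\ge T_1$ it is a free wave, which we call $\cR(g,\lambda)$. By \eqref{eq:apriori} both $\phi\in H^{k+1}(Q)$ and $\cR(g,\lambda)\in\cW$ depend boundedly on $(g,\lambda)\in\cU$, uniformly in $(b,c)$. We show that $\cR$ is surjective with a uniform bound.

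2) We start with high frequencies. Let $V$ be a finite sum of modes with $n>N$, so that $\|V\|_{(k-1)}\le\mu_N^{-1}\|V\|_{(k)}$. We solve the problem
\[
P\psi=D(\sigma\psi),\qquad\partial_\nu\psi=0,\qquad\psi=V\ \text{ for }t\ge T_1,
\]
which is damped in the backward time direction. Inequality \eqref{eq:apriori} yields
\begin{equation}\label{eq:psi}
\|\psi\|_{k+1}\lesssim\|V\|_{(k)},\qquad\|\psi\|_k\lesssim\mu_N^{-1}\|V\|_{(k)} .
\end{equation}
We write $\mathrm{Err}$ for terms bounded by $C(\epsilon+\mu_N^{-1})\|V\|_{(k)}^2$, where $C$ does not depend on $N$. For $z=\pt^k\psi$ and $s\le t$, formulas \eqref{eq:energy}, \eqref{eq:commute} and \eqref{eq:psi} imply
\begin{equation}\label{eq:dissipation}
E[z](t)-E[z](s)=\int_s^t\!\int_\Omega\sigma|\pt z|^2\dd x\dd\tau+\mathrm{Err}.
\end{equation}
Let $[s,s+T_0]\subset[3,T_1-1]$. On this interval $\sigma=\chi$, and $|Pz|^2\le2\sigma|\pt z|^2+2|Pz-\sigma\pt z|^2$. Proposition~\ref{prop:obs} thus gives
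\[
E[z](s+T_0)\le3C_0\int_s^{s+T_0}\!\!\int_\Omega\sigma|\pt z|^2\dd x\dd\tau+\mathrm{Err}.
\]
Together with \eqref{eq:dissipation}, this shows $E[z](s)\le(1-\frac1{3C_0})E[z](s+T_0)+\mathrm{Err}$. We use this inequality on $j$ consecutive intervals and \eqref{eq:dissipation} on the rest of $[1,T_1]$. As a result,
\[
E[z](1)\le\tfrac1{25}\|V\|_{(k)}^2+\mathrm{Err}.
\]

Now take $(g,\lambda)=(\sigma\psi,0)$, whose norm is bounded by $C\|V\|_{(k)}$. Let $\phi$ be the corresponding solution from step 1). The difference $\varrho=\psi-\phi$ solves $P\varrho=0$, equals $\psi$ for $t\le2$, and equals $V-\cR(g,0)$ for $t\ge T_1$. By \eqref{eq:apriori}, also $\varrho$ satisfies \eqref{eq:psi}. In particular, its mode $n=0$ only contributes a term $\mathrm{Err}$. Using \eqref{eq:energy} and \eqref{eq:commute} with $\sigma=0$, we conclude
\[
\|V-\cR(g,0)\|_{(k)}^2=E[\pt^k\varrho](T_1)+\mathrm{Err}=E[z](1)+\mathrm{Err}.
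\]
We fix a large $N$. For small $\epsilon$ we then have $\|V-\cR(g,0)\|_{(k)}\le\frac14\|V\|_{(k)}$.

3) For the low frequencies, let $\cR_0$ be the operator $\cR$ for $P=\Box$. We claim that the waves $\cR_0(g,\lambda)$ with $g\in C_c^\infty((1,T_1)\times B)$ and $\lambda\in\R$ are dense in $\cW$. By Duhamel's formula, a functional annihilating them is represented by a free wave $\psi$ with polynomially bounded coefficients such that $\langle\psi,\pt g+\lambda\zeta\rangle=0$ for all these $(g,\lambda)$. Hence $\pt\psi$ vanishes on $(1,T_1)\times B$. Its mollifications in time are smooth free waves, and they vanish identically by Lemma~\ref{lem:wave}\,b). So $\psi$ is constant, and $\langle\psi,\zeta\rangle=0$ gives $\psi=0$, as claimed.

On the finite-dimensional space of the modes $n\le N$, there is thus a linear map $V\mapsto(g,\lambda)$ with smooth values such that $\|V-\cR_0(g,\lambda)\|_{(k)}\le\frac18\|V\|_{(k)}$. It does not depend on $(b,c)$. The corresponding solution $\phi_0$ for $\Box$ is smooth, and hence
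\[
\|P\phi_0-Dg-\lambda\zeta\|_k\le C_N\,\epsilon\,\|V\|_{(k)} .
\]
For small $\epsilon$, inequality \eqref{eq:apriori} again yields $\|V-\cR(g,\lambda)\|_{(k)}\le\frac14\|V\|_{(k)}$.

4) By steps 2) and 3), for each $V$ in a dense subspace of $\cW$ there is an element of $\cU$ with norm at most $C\|V\|_{(k)}$ whose image approximates $V$ up to $\frac12\|V\|_{(k)}$. Summing a geometric series, we reach each $V\in\cW$ exactly, with a uniform bound. Finally, let $\phi_F$ solve $P\phi_F=F$, $\partial_\nu\phi_F=0$, and vanish for $t\le-7/4$. It satisfies $\|\phi_F\|_{k+1}\lesssim\|F\|_k$. We choose $(g,\lambda)$ with $\cR(g,\lambda)=-\phi_F$ for $t\ge T_1$ and add the two solutions.
\end{proof}

\begin{proposition}\label{prop:potential}
Assume (H) and \eqref{eq:k0}. There are $T_2,r_0>0$ with the following property. Let $W_0\in\cS^k$, let $u_0$ be a gradient, and let $\|W_0\|_{H^k}\le r_0$. Then there is a trajectory $W$ of order $k$ on $[0,T_2]$ from $W_0$ to $0$. Its velocity is a gradient at each time, its control has the form $\nabla g$, and
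\[
|W|_k+\|g\|_{H^{k+1}((0,T_2)\times\Omega)}\lesssim\|W_0\|_{H^k}.
\]
\end{proposition}

\begin{proof}
Let $T_2=T_1+1$ and $\eta=\|W_0\|_{H^k}$.

1) Lemma~\ref{lem:stability} and time reversal provide the unforced solution $W^-$ on $[-2,0]$ with $W^-(0)=W_0$ and $|W^-|_k\lesssim\eta$. Its velocity is a gradient by Lemma~\ref{lem:weber}. We set
\[
\phi^-(t)=\psi_{u_0}-\int_0^t\big(h^-+\tfrac12|u^-|^2\big)\dd\tau .
\]
Because of \eqref{eq:lamb}, the solution $W^-$ is given by \eqref{eq:ansatz} with $\phi=\phi^-$ and $g=0$. So $|\phi^-|_{k+1}\lesssim\eta$, and \eqref{eq:mass} shows that $P^-\phi^-=0$ for the operator with the coefficients $(u^-,c(h^-))$. Take a smooth function $\beta(t)$ which is $0$ for $t\le-3/2$ and $1$ for $t\ge-1$. Then
\[
F\coloneqq P^-(\beta\phi^-)=\beta''\phi^-+2\beta'\,(\pt+u^-\cdot\nabla)\phi^-,
\]
extended by $0$, satisfies $\|F\|_k\lesssim\eta$.

2) Let $\cB$ be the set of $Z=(\phi,g,\lambda)$ with $\|\phi\|_{k+1}+\|g\|_{k+1}+|\lambda|\le C_*\eta$ and
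\begin{gather*}
\partial_\nu\phi=0,\qquad\phi=\phi^-\ \text{ for }t\le0,\qquad\phi=0\ \text{ for }t\ge T_1,\\
\supp g\subset[1,T_1]\times\supp\chi .
\end{gather*}
It is convex and compact in $C^2(\ol Q)^2\times\R$. For large $C_*$ it is not empty, as one sees by a higher-order reflection of $\phi^-$ in time and a cutoff. For $Z\in\cB$ we define $W_Z$, $P_Z$ and $D_Z$ through \eqref{eq:def-P} and \eqref{eq:ansatz}, and we put
\[
\Xi(Z)=\big\{(\tilde\phi,\tilde g,\tilde\lambda)\in\cB\bigm|P_Z\tilde\phi=D_Z\tilde g+\tilde\lambda\zeta\ \text{ on }Q\big\}.
\]
These sets are convex, and the graph of $\Xi$ is closed.

If $C_*r_0$ is small, Lemma~\ref{lem:linear} applies to $P_Z$ and $F$ and gives a triple $(\phi_1,\tilde g,\tilde\lambda)$. For $t\le0$ we have $P_Z=P^-$, so that $\phi_1=\beta\phi^-$ there by the energy estimate. The function $\tilde\phi=\phi_1+(1-\beta)\phi^-$ thus equals $\phi^-$ for $t\le0$ and solves $P_Z\tilde\phi=D_Z\tilde g+\tilde\lambda\zeta$. The norm of $(\tilde\phi,\tilde g,\tilde\lambda)$ is at most $C\eta$, with $C$ independent of $C_*$. We fix $C_*\ge C$ and then $r_0$. So $\Xi(Z)$ is not empty, and Theorem~\ref{thm:kakutani} provides $Z=(\phi,g,\lambda)\in\Xi(Z)$.

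3) The $C^1$-function $W_Z$ satisfies $W_Z(0)=W_0$, $W_Z(T_2)=0$, and \eqref{eq:lamb} with $f=\nabla g$. Formula \eqref{eq:mass} gives $\pt\rho+\div(\rho u)=-\lambda\zeta\rho/c$. We integrate over $(0,T_2)\times\Omega$. Since the mass equals $|\Omega|$ at both ends, it follows that $\lambda=0$. Hence $W_Z$ solves \eqref{eq:sym} with the control $\nabla g\in H^k$. By \eqref{eq:lipschitz} it coincides with the solution in $\cG^k$ from Lemma~\ref{lem:stability}, which also yields the bound for $|W_Z|_k$.
\end{proof}

\section{Exact controllability}\label{sec:main}

We first construct one cycle of the pump. It leads from rest to rest, and the Helmholtz decomposition identifies the displacement of the particles.

\begin{lemma}\label{lem:pump}
Assume (H) and \eqref{eq:k0}. There is a time $T_3$ such that for each $w_*\in C_c^\infty(B,\R^d)$ and all small $s>0$ there is a trajectory of order $k+1$ on $[0,T_3]$ from $0$ to $0$ with a control
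\begin{equation}\label{eq:pump-force}
f=\nabla g+\pt w+(\curl w)u,\qquad w(t,x)=s\,\zeta(t)\,w_*(x).
\end{equation}
With constants depending on $w_*$, it satisfies $|W|_{k+1}+\|f\|_{H^{k+1}((0,T_3)\times\Omega)}\lesssim s$ and
\begin{equation}\label{eq:displacement}
\|X(T_3)-\mathrm{id}-s\,\PP w_*\|_\infty\lesssim s^2 .
\end{equation}
\end{lemma}

\begin{proof}
We use the previous results with $k+1$ in place of $k$. On $[0,1]$ we apply Proposition~\ref{prop:feedback} with $\bar W=0$, $\delta=\delta_0$, $M=1$, $W_0=0$, $f_0=\pt w$, $\Theta=\curl w$, $\gamma=0$, and $\eta=Cs$. By Lemma~\ref{lem:weber} the field $u-w$ is a gradient, and hence so is $u(1)$. We continue with Proposition~\ref{prop:potential} and reach $0$ at time $T_3=1+T_2$. It remains to prove \eqref{eq:displacement}.

The field $\int_0^{T_3}\rho u\dd t$ is tangential. It is also divergence-free, since $\rho=1$ at both ends. Moreover, $\PP u=\PP w$ on $[0,T_3]$. With errors in $H^2(\Omega)\subset L^\infty(\Omega)$, we thus obtain
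\[
\int_0^{T_3}u\dd t=\int_0^{T_3}\rho u\dd t+O(s^2)=\PP\int_0^{T_3}\rho u\dd t+O(s^2)=s\,\PP w_*+O(s^2).
\]
As $u$ and $\nabla u$ are of size $O(s)$, the left-hand side differs from $X(T_3)-\mathrm{id}$ by $O(s^2)$.
\end{proof}

Lemmas~\ref{lem:flush} and \ref{lem:pump} together with Propositions~\ref{prop:feedback} and \ref{prop:potential} now lead to our main result. Recall that $k_0=4$ if (M) holds.

\begin{theorem}\label{thm:main}
Assume (H) and let $k\ge k_0$. Then there are $\eps_0,C>0$ such that the following holds for $0<\eps\le\eps_0$ and $T\ge C/\eps$. For all states $W_0,W_1\in\cS^k$ with
\[
\|W_0\|_{H^k}\le\eps,\qquad\|W_1\|_{H^k}\le\eps,
\]
there is a force $f\in H^k((0,T)\times\Omega)$ with compact support in $(0,T)\times\omega$ such that the solution $W$ of \eqref{eq:sym} with $W(0)=W_0$ exists in $\cG^k([0,T])$ and satisfies
\[
W(T)=W_1 .
\]
Moreover, $|W(t)|_k\le C\eps$ on $[0,T]$, and $\|f\|_{H^k(I\times\Omega)}\le C\eps$ for each interval $I\subset(0,T)$ of length $1$.
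\end{theorem}

\begin{proof}
It is enough to steer $W_0$ to $0$ in time $O(1/\eps)$ with the stated bounds. Indeed, we can then do the same for $(h_1,-u_1)$, reverse the second trajectory, and insert a period of rest.

1) We build a reference trajectory $\bar W$ depending on a large integer $n$. Take $w_i$ and $Y_i$ from Lemma~\ref{lem:flush}. For $i=1,\dots,q$ in turn, we run $n$ times the cycle from Lemma~\ref{lem:pump} with $w_*=w_i$ and $s=1/n$, and then we stay at rest on an interval $I_i$ of length $n$. The total time is $\bar T=qn(T_3+1)$. We have
\[
\bar W(0)=\bar W(\bar T)=0,\qquad|\bar W|_{k+1}\le\delta\coloneqq K/n
\]
for a constant $K\ge1$. The control has the form $\bar f=\nabla\bar g+\pt w+(\curl w)\bar u$, where $w\in C_c^\infty((0,\bar T)\times B)$ consists of the fields in \eqref{eq:pump-force}. There is a constant $M\ge1$ independent of $n$ such that $\delta\bar T\le M$ and $|\curl w|_k\le M\delta$.

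By \eqref{eq:displacement}, the particle map of one cycle differs by $O(n^{-2})$ from $\exp(n^{-1}\PP w_i)$. The latter map has Lipschitz constant $1+O(n^{-1})$. Adding up the errors of the $qn$ cycles, we see that the flow $\bar X$ of $\bar u$ satisfies
\begin{equation}\label{eq:reference-flow}
\|\bar X(t)-Y_i\|_\infty\lesssim1/n,\qquad t\in I_i .
\end{equation}

2) Let $\pi_1,\dots,\pi_q$ be a smooth partition of unity on $\ol\Omega$ with $Y_i(\supp\pi_i)\subset\omega_0$. Choose smooth functions $\beta_i(t)$ which pass from $1$ to $0$ within a compact part of the interior of $I_i$, such that their derivatives of the orders $1,\dots,k+1$ are $O(1/n)$. We set
\[
v(t,x)=\sum_{i=1}^q\beta_i(t)\,\pi_i(x)\,u_0(x).
\]
Then $v(0)=u_0$ and $v(\bar T)=0$, and $|\pt v|_k\le\delta\eta$ for $\eta=K'\eps$ and a constant $K'\ge1$.

Let $n=\lfloor\kappa_1/\eps\rfloor$ for a small $\kappa_1>0$. Decreasing first $\kappa_1$ and then $\eps_0$, we achieve $\eta\le\kappa\delta$ and $\delta\le\delta_0$. We apply Proposition~\ref{prop:feedback} with $f_0=0$, $\Theta=\curl w$, and $\gamma=\pt v$. It gives a trajectory $W$ on $[0,\bar T]$ with $W(0)=W_0$, $|W-\bar W|_k\lesssim\eps$, and the control
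\begin{equation}\label{eq:final-force}
f=\nabla\bar g+\pt w+(\curl w)u+\cK(A^*\pt v).
\end{equation}

3) The Lipschitz constant of $\bar u$ is $O(1/n)$, and $\bar T=O(n)$. Gronwall's inequality thus yields $\|X(t)-\bar X(t)\|_\infty\lesssim\eps n\le\kappa_1$. By \eqref{eq:reference-flow},
\[
\|X(t)-Y_i\|_\infty\lesssim\kappa_1+1/n,\qquad t\in I_i,
\]
with a constant independent of $\kappa_1$ and $\eps$. We now fix $\kappa_1$ and then decrease $\eps_0$ such that $X(t)$ maps $\supp\pi_i$ into $\omega_0$ for $t\in I_i$. Then $A^*\pt v$ is supported in $\omega_0$ at all times. In view of \eqref{eq:def-K}, it differs from $\cK(A^*\pt v)$ by a gradient.

So Lemma~\ref{lem:weber} applies to \eqref{eq:final-force}. Since $w(\bar T)=v(\bar T)=0$, the velocity $u(\bar T)$ is a gradient. We also have $W(\bar T)\in\cS^k$ and $\|W(\bar T)\|_{H^k}\lesssim\eps$. For small $\eps_0$, Proposition~\ref{prop:potential} steers this state to $0$ in time $T_2$. All asserted bounds follow, because $n$ is comparable to $1/\eps$.
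\end{proof}

For a Mach number $\Ma>0$, consider \eqref{eq:euler} with the momentum equation
\begin{equation}\label{eq:mach}
\pt u+u\cdot\nabla u+\Ma^{-2}\rho^{-1}\nabla p(\rho)=f .
\end{equation}
A state $(h,u)$ is admissible for this system if $(h,\Ma\,u)\in\cS^k$. In the next result the velocities may be large and need not be close to divergence-free fields.

\begin{corollary}\label{cor:mach}
Assume (H) and let $k\ge k_0$. For all $R,T>0$ there is a number $\Ma_0>0$ such that for $0<\Ma\le\Ma_0$ any two admissible states with $\|(h/\Ma,u)\|_{H^k}\le R$ are connected in time $T$ by a solution of the system with \eqref{eq:mach} whose force is supported in $\omega$. Along this solution $\|(h/\Ma,u)\|_{H^k}$ is bounded independently of $\Ma$.
\end{corollary}

\begin{proof}
The function $\tau\mapsto(h,\Ma\,u)(\Ma\,\tau)$ solves \eqref{eq:sym} on $[0,T/\Ma]$ with the force $\Ma^2f(\Ma\,\tau)$. We apply Theorem~\ref{thm:main} with $\eps=\Ma\max\{R,C/T\}$.
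\end{proof}

We do not claim that the forces in this corollary are bounded uniformly in $\Ma$. Finally, we show that the condition on the boundary and the time scale in Theorem~\ref{thm:main} are sharp. As in the incompressible case, both facts come from Kelvin's circulation theorem.

\begin{proposition}\label{prop:sharp}
Let $\omega\subset\ol\Omega$ be relatively open and $k\ge4$.

a) If $\omega$ misses a component $\Gamma$ of $\partial\Omega$, then $\cS^k$ contains arbitrarily small states which no trajectory connects to $0$.

b) If a trajectory on $[0,T]$ connects $W_0$ to $0$ and $\curl u_0(x)\ne0$ at some $x\in\Omega$, then $T\,\|u\|_\infty\ge\dist(x,\omega)$.
\end{proposition}

\begin{proof}
For a closed $C^1$-curve $\ell$ in $\ol\Omega$, formulas \eqref{eq:lamb} and \eqref{eq:lie} yield
\begin{equation}\label{eq:kelvin}
\frac{\mathrm d}{\mathrm dt}\oint_{X(t)\ell}u\cdot\mathrm dx=\oint_{X(t)\ell}f\cdot\mathrm dx .
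\end{equation}

a) Curves in $\Gamma$ stay in $\Gamma$, where controls vanish. A state which can be steered to $0$ thus has no circulation along such curves. Take a simple closed curve $\ell\subset\Gamma$ and a smooth field $f_*$ on $\ol\Omega$ with $\oint_\ell f_*\cdot\mathrm dx=1$. We solve \eqref{eq:sym} on $[0,1]$ with $W(0)=0$ and the force $s\zeta f_*$, for small $s>0$. By Lemma~\ref{lem:stability}, the state $W(1)\in\cS^k$ has norm $O(s)$. By \eqref{eq:kelvin}, its circulation along $X(1)\ell\subset\Gamma$ is $s+O(s^2)\ne0$.

b) Otherwise the particles starting near $x$ never enter $\omega$. Then \eqref{eq:kelvin} shows that $u_0$ has no circulation along closed curves near $x$, contradicting $\curl u_0(x)\ne0$.
\end{proof}

\appendix
\section{Appendix}

\subsection*{Product and div-curl estimates}
The first lemma is a well-known consequence of Sobolev's embedding. For the second one see, e.g., \cite{BB74}.

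\begin{lemma}\label{lem:product}
Let $U\subset\R^n$ be a bounded Lipschitz domain, and let the integers $0\le r\le\min\{r_1,r_2\}$ satisfy $r_1+r_2-r>n/2$. Then multiplication is bounded from $H^{r_1}(U)\times H^{r_2}(U)$ to $H^r(U)$.
\end{lemma}

\begin{lemma}\label{lem:elliptic}
For integers $j\ge0$ we have
\begin{align*}
\|v\|_{H^{j+1}}&\lesssim\|\div v\|_{H^j}+\|\curl v\|_{H^j}+\|v\|_{L^2}&&\text{if }v\cdot\nu=0,\\
\|\phi\|_{H^{j+2}}&\lesssim\|\Delta\phi\|_{H^j}+\|\phi\|_{L^2}&&\text{if }\partial_\nu\phi=0,
\end{align*}
and $\|\psi_v\|_{H^{j+1}}\lesssim\|v\|_{H^j}$ for all $v$. In each case the left-hand side is finite if the right-hand side is.
\end{lemma}

\subsection*{Linear wave equations}
Part a) of the next lemma belongs to the classical theory of mixed problems, see \cite{Ika68}. Part b) is the global form of Holmgren's theorem, see \cite{Lio88}.

\begin{lemma}\label{lem:wave}
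a) Let $P$ be given by \eqref{eq:def-P} with smooth coefficients and $|b|^2<c$ on $\ol Q$, and let $P_1$ be a first-order operator with smooth coefficients. If $F\in C^\infty(\ol Q)$ vanishes for $t\le t_0$, where $t_0\in J$, then $P\phi+P_1\phi=F$, $\partial_\nu\phi=0$, has a unique smooth solution vanishing for $t\le t_0$. The same holds with reversed time.

b) A smooth solution of $\Box\psi=0$ on $\R\times\Omega$ which vanishes on $I\times B$ for an interval of length greater than $2d_\Omega$ vanishes on $\Omega$ for all times near the midpoint of $I$.
\end{lemma}

We state the propagation theorem of Melrose and Sj\"ostrand \cite{MS78} in its Sobolev form, see Section~3 of \cite{BLR92}. A function is \emph{microlocally $H^1$} at a covector if it is mapped into $H^1$ by a pseudodifferential operator of order $0$ which is elliptic there. Over the boundary one uses tangential covectors and tangential operators.

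\begin{theorem}\label{thm:propagation}
Let $\mathcal M$ be a compact manifold with boundary, and let $\mathsf g(t)$ be a smooth family of Riemannian metrics on it, for $t$ in an open interval $I$. Let $\mathbf P$ have smooth coefficients and the principal part $\pt^2-\Delta_{\mathsf g(t)}$. Assume that $\Phi$ and $\mathbf P\Phi$ belong to $L^2(I\times\mathcal M)$ and that $\Phi$ satisfies the homogeneous Neumann condition of $\mathsf g(t)$.

a) The function $\Phi$ is microlocally $H^1$ at all elliptic points, in the interior and on the boundary.

b) If $\Phi$ is microlocally $H^1$ at one point of a generalized bicharacteristic without contacts of infinite order, then this is true at all of its points.

c) If $\Phi$ is microlocally $H^1$ everywhere, then $\Phi\in H^1(I'\times\mathcal M)$ for compact $I'\subset I$.
\end{theorem}

The operator $\mathbf P$ in the proof of Proposition~\ref{prop:obs} has this form on $\mathcal M=\ol\Omega\times\mathbb T$ after a change of variables by the flow of $b$. This flow preserves the boundary and turns $D$ into $\pt$. The condition $\partial_\nu\Phi=0$ is the conormal one, and hence it becomes the Neumann condition of the new metric.

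\subsection*{Fixed points}
We use Kakutani's theorem in the version of \cite{Fan52}.

\begin{theorem}\label{thm:kakutani}
Let $\cB$ be a non-empty, convex and compact subset of a Banach space. Let $\Xi$ assign to each $Z\in\cB$ a non-empty convex subset of $\cB$, and let its graph be closed. Then $Z\in\Xi(Z)$ for some $Z\in\cB$.
\end{theorem}

\end{document}
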